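\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{{\bf x}}
\newcommand{\y}{{\bf y}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\renewcommand{\d}{{\rm d}}

\begin{document}

\title{Extremal functions and sharp Hilbert-type inequalities\\ in dimensions 8 and 24}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best constants in the upper Hilbert-type inequalities for well-spaced vectors in $\R^8$ and $\R^{24}$, for all kernels given by Gaussian subordination. They are sums over the $E_8$ and Leech lattices. The source is a monotonicity formula: the Gaussian energy of any finite set, minus that of the lattice and divided by the pressure of the lattice, increases with the parameter of the Gaussian. The sphere packing theorems and the universal optimality of these lattices follow from the two ends of this formula. Its proof is a count of zeros, which also replaces the computer-assisted part of the proof of universal optimality. As a further application, the Leech lattice is the ground state, among all configurations, of every Lennard-Jones potential with a summable tail.
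\end{abstract}

\maketitle

\section{Introduction}

This paper studies how the optimal minorant of the Gaussian $\F_\lambda(\x)=e^{-\pi\lambda|\x|^2}$ depends on $\lambda>0$, when the usual restriction on the support of its Fourier transform is relaxed to a restriction on the sign. In dimensions $8$ and $24$ we show that this dependence is monotone, and we deduce sharp inequalities of Hilbert type.

\subsection{The extremal problem}
Vectors in $\R^N$ are written in bold, and $\widehat f(\y)=\int f(\x)e^{-2\pi i\x\cdot\y}\d\x$. For a nonnegative Borel measure $\mu$ on $(0,\infty)$ put
\[
\Q_\mu(\y)=\int_0^\infty\lambda^{-N/2}e^{-\pi|\y|^2/\lambda}\,\d\mu(\lambda).
\]
These kernels include the Gaussians and the powers $|\y|^{-s}$. Given $\delta>0$, we ask for the least $C$ such that
\begin{equation}\label{hilb}
\sum_{j\ne l}a_j\overline{a_l}\,\Q_\mu(\y_j-\y_l)\le C\sum_j|a_j|^2
\end{equation}
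for all finite families of complex numbers $a_j$ and of vectors $\y_j$ with $|\y_j-\y_l|\ge\delta$ for $j\neq l$.

For $N=1$, inequalities of this kind go back to Hilbert and to Montgomery and Vaughan \cite{MV}. The Beurling--Selberg majorants of \cite{GV,CLV} give the best $C$. Carneiro and Littmann \cite{CL} constructed the extremal majorants and minorants of exponential type for the Gaussian in every dimension, and obtained \eqref{hilb} for all $N$ \cite[\S6.2]{CL}.

Their constants are in general not optimal for $N\ge2$, for a geometric reason. Let $\mu$ be a unit mass that moves to infinity. The best $C$ then tends to the largest possible number of $\delta$-spaced points per unit volume (take $a_j=1$ in one direction, and use Schur's test in the other). The constant of \cite{CL} tends to the reciprocal of the volume of a ball of diameter $\delta$. Thus the problem contains the sphere packing problem. To our knowledge it has not been solved in any dimension $N\ge2$.

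\subsection{Fourier interpolation}
From now on $(N,n_0)$ is $(8,1)$ or $(24,2)$, and $\Lambda$ is $E_8$ or the Leech lattice, respectively. Up to isometry, $\Lambda$ is the only even unimodular lattice in $\R^N$ with minimal squared length at least $2n_0$ \cite{CS}. Its nonzero vectors lie in
\[
Z=\{\x\in\R^N;\ |\x|^2=2n\text{ for some integer }n\ge n_0\}.
\]
We write
\[
\Theta(\lambda)=\sum_{\x\in\Lambda}\F_\lambda(\x),\qquad P(\lambda)=-\frac{2\lambda}{N}\,\Theta'(\lambda)>0 .
\]
Up to normalization, $P$ is the pressure of the lattice. We have $P(\lambda)\sim\lambda^{-N/2}$ as $\lambda\to0$, and $P(\lambda)\sim c\lambda e^{-2\pi n_0\lambda}$ with $c>0$ as $\lambda\to\infty$.

The one deep result that we use is the interpolation theorem of Cohn, Kumar, Miller, Radchenko and Viazovska \cite[Theorems 1.7 and 1.9]{CKMRV}: \emph{the map that sends a radial Schwartz function $f$ on $\R^N$ to the values and radial derivatives of $f$ and $\widehat f$ at the radii $\sqrt{2n}$, $n\ge n_0$, is an isomorphism onto the space of quadruples of rapidly decreasing sequences.} In particular there is a unique radial Schwartz function $\LL_\lambda$ such that $\F_\lambda-\LL_\lambda$ and $\widehat\LL_\lambda$ vanish to second order on $Z$.

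\begin{theorem}\label{Thm1}
For each $\x\in\R^N$ the functions
\begin{equation}\label{quot}
\lambda\mapsto\frac{\F_\lambda(\x)-\LL_\lambda(\x)}{P(\lambda)}\qquad\text{and}\qquad\lambda\mapsto\frac{\widehat\LL_\lambda(\x)}{P(\lambda)}
\end{equation}
are nonnegative and nondecreasing on $(0,\infty)$. The first is strictly increasing if $\x\notin Z$, and the second if $\x\notin Z\cup\{0\}$.
\end{theorem}

The monotonicity is the new assertion. The nonnegativity is the inequality which, through the linear programming bound of \cite{CK,CdCI}, gives the universal optimality of $\Lambda$. It was proved in \cite{CKMRV} by interval arithmetic. We do not assume it. It comes out of our argument together with the monotonicity, with no numerical verification.

Proofs by hand were previously found for the one-variable inequalities behind the packing theorems \cite{Via,CKMRV24}, by Romik \cite{Ro} and Lee \cite{Lee1}. Lee \cite{Lee2} also treated an auxiliary inequality from \cite{CKMRV}.

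\subsection{A monotonicity formula}
For a set $Y$ let $\delta_Y$ be its counting measure. We say that a sequence of nonempty finite sets $Y\subset\R^N$ \emph{crystallizes on} a lattice $L$ if the following holds. For every vague neighborhood $\mathcal W$ of $\{\delta_{OL};\ O\text{ orthogonal}\}$, the proportion of $\y\in Y$ with $\delta_{Y-\y}\notin\mathcal W$ tends to zero.

\begin{theorem}\label{Thm2}
For $\y_1,\dots,\y_M\in\R^N$ and $a_1,\dots,a_M\ge0$, not all zero, let
\[
D(\lambda)=\frac1{P(\lambda)}\left\{\frac{\sum_{j,l}a_ja_l\,\F_\lambda(\y_j-\y_l)}{\sum_ja_j^2}-\Theta(\lambda)\right\}.
\]
\begin{enumerate}
\item[(i)] The function $D$ is nondecreasing on $(0,\infty)$.
\item[(ii)] Fix $0<\lambda_1<\lambda_2$ and take all $a_j=1$. A sequence of finite sets along which $D(\lambda_2)-D(\lambda_1)\to0$ crystallizes on $\Lambda$.
\end{enumerate}
\end{theorem}

No condition on the spacing or the density of the points is imposed here.

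\subsection{Hilbert-type inequalities}
Let $\Lambda_\delta=\delta(2n_0)^{-1/2}\Lambda$, the dilate of $\Lambda$ with minimal distance $\delta$.

\begin{theorem}\label{Thm3}
Let $\delta>0$, and let $\mu\neq0$ be a nonnegative Borel measure on $(0,\infty)$ for which $C=\sum_{\x\in\Lambda_\delta\setminus\{0\}}\Q_\mu(\x)$ is finite. Then \eqref{hilb} holds with this constant, and with no smaller one. A sequence of $\delta$-spaced sets for which, with $a_j=1$, the ratio of the two sides of \eqref{hilb} tends to $1$ crystallizes on $\Lambda_\delta$.
\end{theorem}

For example, if $N=8$ and $s>8$, we obtain the sharp inequality
\begin{equation}\label{power8}
\sum_{j\ne l}\frac{a_j\overline{a_l}}{|\y_j-\y_l|^s}\le\frac{240\,\zeta(s/2)\,\zeta(s/2-3)}{\delta^s}\sum_j|a_j|^2 .
\end{equation}
Thus $\Lambda$, which minimizes all these energies at a given density, maximizes them at a given spacing. For $a_j=1$, upper bounds of this type for spherical codes appear in \cite{BDHSS}. Theorem \ref{Thm2} also allows the subordinating measure to change sign once. This leads to the result on Lennard-Jones potentials in Section \ref{App}.

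\smallskip

The idea of the proof of Theorem \ref{Thm1} is the following. After a conformal change of variable, $\lambda\mapsto\F_\lambda(\x)-\LL_\lambda(\x)$ becomes a holomorphic function on a half-strip. Its real part on two sides of the half-strip is determined by its values on the third. Boundary relations of this shape occur in the conformal bootstrap \cite{MP}, whose link with sphere packing was found in \cite{HMR}. A failure of monotonicity produces a linear combination of such functions with a double zero. We integrate it against an explicit function with a double pole at that point, and obtain an identity whose two sides have opposite signs.

\section{Meromorphic functions with prescribed poles}\label{Sec2}

\subsection{Orthogonal polynomials}
Fix $u_1>0$. We write $p=\sinh^2u$ and $p_1=\sinh^2u_1$, and consider on $(0,1)$ the measure
\[
\d m(\xi)=\frac{\d\xi}{2\sqrt{1-\xi}\,(1+p_1\xi)^2}.
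\]
For a real polynomial $R$ and real $u$ define
\[
\psi_R(p)=\int_0^1\frac{R(\xi)\,\d m(\xi)}{1+p\xi},\qquad\gamma_R(u)=\sinh u\,\cosh u\ \psi_R(p).
\]
The function $\psi_R$ is analytic for $p>-1$.

\begin{lemma}\label{Lmero}
If $R$ has degree $d\ge2$ and $B(p)=p^dR(-1/p)$, there is a real polynomial $A$ of degree at most $d-1$ such that
\begin{equation}\label{mero}
\gamma_R(u)=\frac{\NN(u)}{p^{d-2}(p-p_1)^2},\qquad\NN(u)=uB(p)+\sinh u\,\cosh u\ A(p).
\end{equation}
\end{lemma}

\begin{proof}
Let $r(\xi)=R(\xi)(1+p_1\xi)^{-2}$. The polynomial $r(\xi)p^{d-2}(p-p_1)^2-B(p)$ in $p$ has degree at most $d$ and vanishes at $p=-1/\xi$. Divide it by $1+p\xi$ and integrate against $\d\xi/(2\sqrt{1-\xi})$ to obtain $A$. Then use
\[
\int_0^1\frac{\d\xi}{2\sqrt{1-\xi}\,(1+p\xi)}=\frac{u}{\sinh u\,\cosh u}.\qedhere
\]
\end{proof}

Thus $\gamma_R$ extends to an odd meromorphic function. In the strip $|\im u|\le\pi$ its only possible poles are $\pm i\pi$, of order at most $2d-4$, and $\pm u_1\pm i\pi$, of order at most $2$. Moreover
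\begin{equation}\label{gprop}
\re\gamma_R(x-i\pi)=\gamma_R(x)\quad(x>0,\ x\ne u_1),\qquad\gamma_R(u)=R(0)u+\alpha_R+o(1)\quad(\re u\to+\infty),
\end{equation}
the latter uniformly in the strip, with $\alpha_R\in\R$.

Let $R_n$ be the orthogonal polynomial of degree $n$ for $m$, normalized by $R_n(0)=1$. Put
\[
\ell(R)=R(0)\quad\text{if }N=8,\qquad\ell(R)=\big(2p_1+\tfrac14\big)R(0)-R'(0)\quad\text{if }N=24.
\]
The zeros of $R_n$ lie in $(0,1)$, so $\ell(R_n)>0$. Define
\[
T_n=R_n-\frac{\ell(R_n)}{\ell(R_{n+1})}\,R_{n+1},\qquad\text{so that }\ \ell(T_n)=0.
\]
We call $R_{n_0+1}$, $T_{n_0}$ and $T_{n_0+1}$ the \emph{test polynomials}, and $n$ will denote the subscript. Each is orthogonal to all polynomials of degree less than $n$, so it changes sign at $n$ points $\xi_1<\dots<\xi_n$ of $(0,1)$. With $\Pi(\xi)=\prod_{j=1}^n(\xi_j-\xi)$, a comparison of leading coefficients gives
\[
R_n=c\,\Pi,\qquad T_n=c'(\xi-\xi_0)\,\Pi,\qquad c,c'>0.
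\]
If $N=8$ then $\xi_0=0$. If $N=24$, the condition $\ell(T_n)=0$ excludes $\xi_0=0$ and reads $-\sum_{j=0}^n1/\xi_j=2p_1+\frac14$. Hence $-1/p_1<\xi_0<0$.

For a test polynomial $R$ and $p>0$, orthogonality gives
\[
\Pi(-1/p)\,\psi_R(p)=\int_0^1\frac{R(\xi)\Pi(\xi)}{1+p\xi}\,\d m(\xi)>0 .
\]
It follows that
\begin{equation}\label{gpos}
\gamma_R>0\ \text{ on }(0,\infty),\qquad\gamma_R(u)\sim cu^{2n+1}\ \text{ as }u\to0,\ \text{ with }c>0 .
\end{equation}
Letting $p\to\infty$, we also see that either $R(0)>0$, or $R(0)=0$ and $\alpha_R>0$.

\subsection{Signs on the imaginary axis}
For $0<\vartheta<\pi$, the number $\widetilde\gamma_R(\vartheta)=\gamma_R(i\vartheta)/i$ is real.

\begin{lemma}\label{Lsign}
The following hold.
\begin{enumerate}
\item[(i)] If $R$ is a test polynomial, then $(-1)^n\widetilde\gamma_R>0$ on $(0,\pi)$.
\item[(ii)] For every $\vartheta_*\in(0,\pi)$ there is $c>0$ such that, for $R=T_{n_0+1}+cT_{n_0}$, the function $(-1)^{n_0}\widetilde\gamma_R$ is positive on $(0,\vartheta_*)$ and negative on $(\vartheta_*,\pi)$.
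\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be a test polynomial or $T_{n_0+1}+cT_{n_0}$ with $c>0$, and let $d$ be its degree. In the last case \eqref{gpos} holds with $n=n_0$. The numbers $B(0)$ and $B(p_1)$ are positive if $R=R_{n_0+1}$, and negative in the other cases.

We count the zeros of the odd real entire function $\NN$ in $|\im u|<\pi$. On $[0,\infty)$ it is nonnegative and vanishes only at $0$ and $u_1$. Therefore
\[
\NN(x+i\pi)=\NN(x)+i\pi B(\sinh^2x)
\]
is nonzero and has nonnegative real part for $x\ge0$. By \eqref{gprop}, the argument of $\NN$ increases by $2\pi d+o(1)$ from $X$ to $X+i\pi$, as $X\to\infty$. Along the path from $X$ to $X+i\pi$ to $i\pi$ it thus changes by $2\pi d+\frac\pi2\,{\rm sgn}\,B(0)$. By symmetry, $\NN$ has exactly $4d+{\rm sgn}\,B(0)$ zeros in the strip.

The double zeros at $\pm u_1$ and the zero of order $2(d-2)+2n+1$ at the origin account for $2d+2n+1$ of them. For $R_n$ we have $d=n$, and for $T_n$ we have $d=n+1$. In both cases no zero is left, and (i) follows from \eqref{gpos}.

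For (ii), part (i) allows us to choose $c>0$ with $\widetilde\gamma_R(\vartheta_*)=0$. Now $d=n+2$ and exactly two zeros are left. They are $\pm i\vartheta_*$, and they are simple.
\end{proof}

\subsection{An additional inequality for $N=24$}
The next lemma will be needed only for $|\x|^2<2$ in dimension $24$.

\begin{lemma}\label{LE}
Let $N=24$ and let $R$ be a test polynomial. Put $Y(y)=y\,\psi_R(y-\frac34)$ for $y\ge\frac34$, and $Y(y)=0$ for $0<y<\frac34$. There is $\alpha\in\R$ such that $E(y)=Y(y)-\frac12R(0)\log y-\alpha$ satisfies
\[
E\ge0\ \text{ on }(0,\infty),\qquad E(y)=\frac{\ell(R)}2\,\frac{\log y}{y}+O\Big(\frac1y\Big)\quad(y\to\infty).
\]
\end{lemma}

\begin{proof}
Write $y=p+\frac34$ and
\[
\phi(\xi)=\frac{(1-\frac34\xi)R(\xi)}{2\sqrt{1-\xi}\,(1+p_1\xi)^2},\qquad\text{so that }\ \phi(0)=\frac{R(0)}2>0,\quad\phi'(0)=-\frac{\ell(R)}2 .
\]
By \eqref{mero}, $Y-\phi(-1/p)\log y$ is analytic at $y=\infty$. This gives $\alpha$ and the expansion of $E$, and shows that $yY'(y)\to\phi(0)$.

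\smallskip
\noindent\emph{Step 1. The function $\phi'$ has exactly $n-1$ zeros in $(0,1)$, and changes sign at each.}
Here $R$ has degree $d\ge3$, and its zeros $\eta_1<\dots<\eta_d$ lie in $(-1/p_1,1)$. We have
\[
\frac{\phi'}{\phi}=\sum_{j=1}^d\frac1{\xi-\eta_j}-\frac2{\xi+1/p_1}+\frac1{2(1-\xi)}-\frac1{\frac43-\xi}.
\]
On $(\eta_j,\eta_{j+1})$ with $j\ge2$ this has negative derivative. Indeed, the terms from $\eta_1$ and $\eta_2$ dominate the term from $-1/p_1$, and the term from $\eta_{j+1}$ dominates the term from $1$.

On $(\eta_1,\eta_2)$ use the variable $v=v(\xi)=\xi/(1+p_1\xi)$. Up to an additive constant,
\[
\log|\phi|=\sum_{j=1}^d\log|v-v(\eta_j)|+\log|v-v(\tfrac43)|-\tfrac12\log|v-v(1)|-(d-\tfrac32)\log|v-1/p_1|.
\]
The negative weights add up to $-(d-1)$, and the $d-1$ points $v(\eta_2),\dots,v(\eta_d)$ are closer to $v$ than are $v(1)$ and $1/p_1$. So $\log|\phi|$ is strictly concave in $v$. Hence each interval $(\eta_j,\eta_{j+1})$ contains exactly one zero of $\phi'$, and it is a sign change.

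On $(\eta_d,1)$ we have $\phi'/\phi>0$. Here the terms from $\eta_1,\eta_2$ dominate the term from $-1/p_1$, while $1/(\xi-\eta_d)>1$ and $1/(\frac43-\xi)\le\frac1{4(1-\xi)}+\frac34$. If $R=R_3$, then $\phi'/\phi<0$ on $(0,\eta_1)$. If $R=T_n$, then $\eta_1<0<\eta_2$, and the zero of $\phi'$ in $(\eta_1,\eta_2)$ is $0$ because $\ell(R)=0$. This proves the claim.

\smallskip
\noindent\emph{Step 2. Conclusion.}
For $p>-1$ let $U(p)=(p+\frac34)\psi_R(p)$ and $W=\big((p+\frac34)U'\big)'$. Then
\[
U'(p)=\int_0^1\frac{\phi(\xi)\,\d\xi}{(1+p\xi)^2},\qquad W(p)=\int_0^1\phi(\xi)\,K_p'(\xi)\,\d\xi,\qquad K_p(\xi)=\frac{\xi(1-\frac34\xi)}{(1+p\xi)^2}.
\]
The function $U$ vanishes at $-\frac34$, and to order $n\in\{2,3\}$ at $0$. By Rolle's theorem, $(p+\frac34)U'$ vanishes at $-\frac34$, at a point of $(-\frac34,0)$, and to order $n-1$ at $0$. Thus $W$ has $n$ distinct zeros $z_1,\dots,z_n$ in $(-\frac34,0]$.

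Suppose that $W$ has another zero $z_0>0$. Choose a nontrivial combination $K=\sum_{j=0}^nc_jK_{z_j}$ that vanishes at $\xi=1$ and at the $n-1$ zeros of $\phi'$. Since
\[
\sum_j\frac{c_j}{(z_j+1/\xi)^2}=\int_0^\infty se^{-s/\xi}\sum_jc_je^{-z_js}\,\d s,
\]
the Descartes rule of signs for Laplace transforms \cite[Part V, Problems 75 and 80]{PS} shows that $K$ has at most $n$ zeros in $(0,1]$, counted with multiplicity. So $\phi'K$ has constant sign on $(0,1)$. As $K(0)=K(1)=0$, this contradicts $0=\int_0^1\phi K'=-\int_0^1\phi'K$.

Therefore $yY'(y)$ is monotone on $[\frac34,\infty)$, where it runs from $0$ to $\phi(0)$. It follows that the continuous function $E$ is nonincreasing on $(0,\infty)$. It tends to $0$ at infinity, so it is nonnegative.
\end{proof}

\section{An identity on the half-strip}\label{Sec3}

\subsection{Preliminaries}
Let $k=N/2$, which is a multiple of $4$. Let $\mathsf a_n$ (respectively $\mathsf b_n$) be the radial Schwartz function whose value (respectively radial derivative) at $\sqrt{2n}$ is $1$ and whose other interpolation data vanish. These functions are real. By the open mapping theorem, each of their Schwartz seminorms grows at most polynomially in $n$. For $\im\tau>0$ put
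\begin{equation}\label{Lser}
\LL(\tau,\x)=\sum_{n\ge n_0}\big\{\mathsf a_n(\x)+2\pi i\tau\sqrt{2n}\,\mathsf b_n(\x)\big\}e^{2\pi in\tau},
\end{equation}
so that $\LL_\lambda=\LL(i\lambda,\cdot)$. Its Fourier transform $\widehat\LL(\tau,\x)$ is the same series with $\widehat{\mathsf a}_n$ and $\widehat{\mathsf b}_n$. With $\rho=|\x|^2$ we have, as in \cite{CKMRV},
\begin{equation}\label{Hdef}
H_\rho(\tau):=e^{\pi i\rho\tau}-\LL(\tau,\x)=\tau^{-k}\,\widehat\LL(-1/\tau,\x).
\end{equation}
Indeed, the two expressions have the same interpolation data as functions of $\x$.

Poisson summation over $\Lambda$, applied to $\x\cdot\nabla\LL_\lambda$ and to $\LL_\lambda$, gives
\begin{equation}\label{origin}
\widehat\LL_\lambda(0)=P(\lambda),\qquad H_0(i\lambda)=\Theta(\lambda)-P(\lambda).
\end{equation}
Hence $H_0(it)=t^{-k}P(1/t)>0$, and the two functions in \eqref{quot} are
\begin{equation}\label{quot2}
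\frac{H_\rho(i\lambda)}{P(\lambda)}\qquad\text{and}\qquad\frac{H_\rho(i/\lambda)}{H_0(i/\lambda)}.
\end{equation}

\subsection{A change of variable}
We use the classical properties of the theta constants $\theta_2,\theta_3,\theta_4$ (with nome $e^{\pi i\tau}$), of $\Delta(\tau)=e^{2\pi i\tau}\prod_n(1-e^{2\pi in\tau})^{24}$, and of the modular function $\kappa=\theta_2^4/\theta_3^4$; see \cite{WW}. The equation
\[
\kappa(\tau)={\rm sech}^2(u/2)
\]
defines a conformal map $u\mapsto\tau$ from $S=\{\re u>0,\ 0<\im u<\pi\}$ onto the ideal triangle with vertices $0,-1,i\infty$. These vertices correspond to $u=0,i\pi,+\infty$. The map is analytic on $\overline S\setminus\{0,i\pi\}$, and it acts on the sides as follows:
\[
x\mapsto it,\qquad x+i\pi\mapsto it-1,\qquad i\vartheta\mapsto\frac{it_\vartheta}{1-it_\vartheta},\quad\text{where }\kappa(it_\vartheta)=\cos^2(\vartheta/2).
\]
Both $t=t(x)$ and $t_\vartheta$ increase from $0$ to $\infty$. For $u>0$ and $\tau=it$, with $q=e^{-2\pi t}$,
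\begin{equation}\label{prod}
p=\frac{4\theta_3^4\theta_4^4}{\theta_2^8}=\frac{\Delta(\tau)}{64\Delta(2\tau)}=\frac1{64q}\prod_{n\ge1}(1+q^n)^{-24},\qquad\frac{\d u}{\d t}=\pi\theta_3^2\theta_4^2=\pi\prod_{n\ge1}\Big(\frac{1-q^n}{1+q^n}\Big)^4 .
\end{equation}

Let $\Omega=\theta_3^4\theta_4^4$ if $N=8$, and $\Omega=\Delta$ if $N=24$. This is a nonvanishing form of weight $k$ and period $1$. For $\rho\ge0$ define
\[
f_\rho(u)=\frac{H_\rho(\tau)}{\Omega(\tau)},\qquad g_\rho(u)=\frac{e^{\pi i\rho\tau}}{\Omega(\tau)} .
\]

\begin{lemma}\label{Lbdry}
The following hold.
\begin{enumerate}
\item[(i)] For $x>0$ we have $f_\rho(x)-\re f_\rho(x+i\pi)=(1-\cos\pi\rho)\,g_\rho(x)$.
\item[(ii)] For $0<\vartheta<\pi$ we have $\re f_\rho(i\vartheta)=(-1)^{n_0}\omega(\vartheta)H_\rho(it_\vartheta)$, where $\omega>0$ does not depend on $\rho$.
\item[(iii)] In $\overline S$, for every $\varepsilon>0$: near $0$ we have $f_\rho=O(|u|^{2n_0-\varepsilon})$ and $g_\rho=O(|u|^{-2n_0})$; near $i\pi$ we have $f_\rho=O(|u-i\pi|^{-2n_0-\varepsilon})$; near $\infty$ we have $f_\rho-g_\rho=O(|u|e^{-2\re u})$.
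\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Lser}, $\re\LL(it\pm1,\x)=\LL(it,\x)$, and the same holds for $\widehat\LL$. This gives (i). Next, by \eqref{Hdef} and the transformation laws,
\[
H_\rho\Big(\frac{it}{1-it}\Big)=(1-it)^k\,t^{-k}\,\widehat\LL(1+i/t,\x),\qquad\Omega\Big(\frac{it}{1-it}\Big)=(1-it)^k\,\Omega^*(it),
\]
where $\Omega^*=-\theta_2^4\theta_4^4$ if $N=8$, and $\Omega^*=\Delta$ if $N=24$. This gives (ii), with $\omega(\vartheta)=1/|\Omega^*(it_\vartheta)|$.

For (iii), let $u\to0$ and $\tau'=-1/\tau$. Then $|\re\tau'|\le1$, $|e^{\pi i\tau'}|\asymp|u|^2$ and $|\Omega(\tau)|\asymp|\tau'|^k|u|^{2n_0}$. Also $H_\rho(\tau)=O(|\tau'|^{k+1}|u|^{4n_0})$ by \eqref{Hdef}.

As $u\to i\pi$, put $\tau'=-1/(\tau+1)$. The same estimates hold for $e^{\pi i\tau'}$ and $\Omega$, with $|u-i\pi|$ in place of $|u|$. By \eqref{Lser}, $H_\rho(\tau)$ is bounded by a power of $1/\im\tau\asymp|\tau'|$.

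Finally, as $\re u\to\infty$ we have $|e^{\pi i\tau}|\asymp e^{-\re u}$ and $|\Omega|\asymp|e^{2\pi i\tau}|^{n_0-1}$, and we use \eqref{Lser} again.
\end{proof}

We also need a comparison function. Let $Q$ be the Legendre function of the second kind of degree $2n_0$, and put
\[
f_*(u)=\frac{Q(\coth u)}{\sinh^2u}.
\]
The numerator is $u$ times an even real polynomial of degree $2n_0$ in $\coth u$, plus an odd real polynomial of degree $2n_0-1$ in $\coth u$. It is positive for $u>0$ and vanishes to order exactly $2n_0+1$ at $0$. Hence
\begin{equation}\label{fstar}
\re f_*(x+i\pi)=f_*(x),\qquad\re f_*(i\vartheta)=0 .
\end{equation}
Moreover $|f_*|\asymp|u|^{2n_0-1}$ near $0$, $f_*=O(|u-i\pi|^{-2n_0-2})$ near $i\pi$, and $f_*=O(|u|e^{-2\re u})$ near $\infty$.

\subsection{The identity}
Let $R$ be in the span of the test polynomials. Then $\gamma_R=O(|u|^{2n_0+1})$ near $0$, and its pole at $-i\pi$ has order at most $2n_0$. For $X>u_1$ set
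\[
I_R(\rho)=(1-\cos\pi\rho)\int_0^Xg_\rho(x)\gamma_R(x)\,\d x+\re\int_X^{X+i\pi}g_\rho(u)\,\gamma_R(u-i\pi)\,\d u .
\]
This is real analytic in $\rho$. It does not depend on $X$, by Cauchy's theorem and \eqref{gprop}. Letting $X\to\infty$ we find
\begin{equation}\label{Ilarge}
I_R(\rho)=(1-\cos\pi\rho)\int_0^\infty g_\rho\,\gamma_R\,\d x\qquad\text{for }\rho>2(n_0-1).
\end{equation}

\begin{lemma}\label{Lid}
Let $v=\sum_jc_jf_{\rho_j}+c_*f_*$ and $H=\sum_jc_jH_{\rho_j}$ be finite real linear combinations, where $c_*=0$ unless $R=R_{n_0+1}$. If $v(u_1)=v'(u_1)=0$, then
\begin{equation}\label{ident}
\sum_jc_jI_R(\rho_j)=\int_0^\pi H(it_\vartheta)\,(-1)^{n_0}\,\widetilde\gamma_R(\pi-\vartheta)\,\omega(\vartheta)\,\d\vartheta .
\end{equation}
\end{lemma}

\begin{proof}
The function $v(u)\gamma_R(u-i\pi)$ is holomorphic on $\overline S\setminus\{0,i\pi\}$, since the pole at $u_1$ is cancelled. It is $O(|u|^{-\varepsilon})$ near $0$ and bounded near $i\pi$. For the terms $f_{\rho_j}$ this follows from Lemma \ref{Lbdry} (iii). For $f_*$ it holds because $\gamma_{R_{n_0+1}}$ vanishes to order $2n_0+3$ at $0$ and has a pole of order at most $2n_0-2$ at $-i\pi$.

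Integrate over the boundary of $S\cap\{\re u<X\}$ and take real parts. By \eqref{gprop} and the oddness of $\gamma_R$,
\[
\int_0^X\{v(x)-\re v(x+i\pi)\}\gamma_R(x)\,\d x+\re\int_X^{X+i\pi}v(u)\gamma_R(u-i\pi)\,\d u=\int_0^\pi\re v(i\vartheta)\,\widetilde\gamma_R(\pi-\vartheta)\,\d\vartheta .
\]
By Lemma \ref{Lbdry} and \eqref{fstar}, the left side is $\sum_jc_jI_R(\rho_j)+O(X^2e^{-2X})$, and the right side is that of \eqref{ident}.
\end{proof}

\begin{lemma}\label{LI}
If $R$ is a test polynomial, then $I_R(\rho)\ge0$ for all $\rho\ge0$. Moreover $I_{T_{n_0}}(0)=I_{T_{n_0+1}}(0)=0$.
\end{lemma}

\begin{proof}
For $\rho\ge2(n_0-1)$ the inequality follows from \eqref{gpos}, \eqref{Ilarge} and continuity. If $N=8$, the function $\gamma_{T_n}$ is bounded on $(0,\infty)$. The integral in \eqref{Ilarge} is then $O(1/\rho)$ as $\rho\to0$, so $I_{T_n}(0)=0$.

Let $N=24$, $\sigma=1-\rho/2$ and $y=p+\frac34$. On the positive axis $g_\rho=g_0^\sigma g_2^{1-\sigma}$, where $g_2=\prod(1-q^n)^{-24}\ge1$ and $g_0=g_2/q$. By \eqref{prod},
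\[
g_0-64p\ge q^{-1}\{(1-q)^{-24}-(1+q)^{-24}\}\ge48,\qquad g_0-64p=48+O(q).
\]
Hence $r_\rho=g_\rho-(64y)^\sigma$ is nonnegative for $0\le\rho\le2$. It is also $O(\rho\,y^{\sigma-1}+y^{\sigma-2})$ for large $y$, uniformly for bounded $\rho$.

In the notation of Lemma \ref{LE} we have $\gamma_R\,\d x=\frac12Y\,\d y/y$. So, for $\rho>2$,
\[
\int_0^\infty g_\rho\gamma_R\,\d x=\int_0^\infty r_\rho\gamma_R\,\d x+\frac{64^\sigma}2\left\{\int_0^1Yy^{\sigma-1}\d y+\int_1^\infty Ey^{\sigma-1}\d y+\frac{R(0)}{2\sigma^2}-\frac\alpha\sigma\right\}.
\]
The right side is meromorphic for $\re\rho>0$. For $0<\sigma<1$ the expression in braces equals $\int_0^\infty Ey^{\sigma-1}\d y$. By analytic continuation,
\[
I_R(\rho)=(1-\cos\pi\rho)\left\{\int_0^\infty r_\rho\gamma_R\,\d x+\frac{64^\sigma}2\int_0^\infty E(y)y^{\sigma-1}\d y\right\}\ge0\qquad(0<\rho<2).
\]
As $\rho\to0$ the first integral is $O(1/\rho)$. If $R=T_n$, so is the second, since $\ell(T_n)=0$. Thus $I_{T_n}(0)=0$.
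\end{proof}

\section{Proof of Theorem \ref{Thm1}}

We first show that nonnegativity implies monotonicity. We then use monotonicity to propagate nonnegativity from $\rho=0$ to all $\rho$. Call $\rho$ a \emph{node} if $\rho=2n$ with $n\ge n_0$. Then $H_\rho=0$, and there is nothing to prove. If $\rho$ is not a node, then $H_\rho$ is not identically zero. This follows from Lemma \ref{Lbdry} (i) if $\rho\notin2\Z$, and from $H_\rho(it)\sim e^{-\pi\rho t}$ ($t\to\infty$) if $\rho<2n_0$.

\subsection{The first quotient}

\begin{lemma}\label{LM1}
Suppose that $\rho\ge0$ is not a node and that $H_\rho(it)\ge0$ for all $t>0$. Then $H_\rho(it)/P(t)$ is positive and strictly increasing.
\end{lemma}

\begin{proof}
If $f_\rho/f_*$ has a critical point $u_1>0$, then $f_\rho-cf_*$ has a double zero at $u_1$ for some $c$. Apply Lemma \ref{Lid} with $R=R_{n_0+1}$. The left side of \eqref{ident} is nonnegative by Lemma \ref{LI}, and the right side is negative by Lemma \ref{Lsign} (i). So there is no critical point. Since $f_\rho/f_*$ is nonnegative and tends to $0$ as $u\to0$, it is positive and strictly increasing. Now
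\[
\frac{H_\rho(it)}{P(t)}=\frac N2\cdot\frac{f_\rho(u)}{f_*(u)}\cdot\frac{Q(\coth u)}{u}\cdot\frac ut\cdot\frac{\Omega(it)/p}{-\Theta'(t)},
\]
and it remains to check that the last three factors are nondecreasing.

By Legendre's equation, $w(u)=Q(\coth u)$ satisfies $w''=2n_0(2n_0+1)w/\sinh^2u$. It is convex and vanishes at $0$, so $w(u)/u$ increases. By \eqref{prod}, $u$ is a convex function of $t$ that vanishes at $0$, so $u/t$ increases.

If $N=24$, then $\Omega/p=64\Delta(2it)$. The quotient $-\Theta'(t)/\Delta(2it)$ is a power series in $q$ with nonnegative coefficients, so it decreases in $t$.

If $N=8$, then $\Omega/p=\chi/4$ with $\chi(t)=\theta_2^8(it)$. The classical identity $\Theta(t)-\Theta(2t)=\frac{15}{16}\chi(t)$ gives
\[
\frac{-\Theta'(t)}{\chi(t)}=\frac{15}{16}\sum_{j\ge0}2^j\cdot\frac{-\chi'(2^jt)}{\chi(2^jt)}\cdot\frac{\chi(2^jt)}{\chi(t)} .
\]
The function $-\chi'/\chi$ is positive and decreasing, because $\chi$ is a positive combination of decaying exponentials. Also $\chi(2t)/\chi(t)=\kappa(2it)/16$ is decreasing. Hence every term decreases.
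\end{proof}

\subsection{The second quotient}

\begin{lemma}\label{LM2}
Suppose that $\rho>0$ and that $H_\rho(it)>0$ for all $t>0$. Then $h(t)=H_0(it)/H_\rho(it)$ is strictly increasing.
\end{lemma}

\begin{proof}
The function $h$ is positive and real analytic, and it tends to $\infty$ as $t\to\infty$. It suffices to show that it has no critical point.

With $s=1/t$ we have $h=P(s)/\widehat\LL(is,\x)$. The numerator of its derivative in $s$ is a nonzero series $\sum_n\pi_n(s)e^{-2\pi ns}$, where the $\pi_n$ are polynomials of degree at most $2$ whose coefficients grow at most polynomially in $n$. The first nonzero term dominates for large $s$. So the critical points of $h$ do not accumulate at $t=0$.

If critical points exist, there is therefore a least critical value $c>0$, attained at some $t_1$. The bounded open set $\{h<c\}$ contains no critical point. By Rolle's theorem it is empty or an interval $(0,t_*)$. Thus $H=H_0-cH_\rho$ is either nonnegative on the positive imaginary axis, or negative for $t<t_*$ and nonnegative for $t\geq t_*$. It is not identically zero.

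The function $v=f_0-cf_\rho$ has a double zero at the point $u_1$ that corresponds to $t_1$. In the first case take $R=T_{n_0}$. In the second, take $R$ from Lemma \ref{Lsign} (ii), with $t_{\pi-\vartheta_*}=t_*$. In both cases the right side of \eqref{ident} is positive. The left side is $I_R(0)-cI_R(\rho)\le0$ by Lemma \ref{LI}. This is a contradiction.
\end{proof}

\subsection{Nonnegativity}
Let $\varsigma(\rho)=\Gamma(n_0-\rho/2)^{-2}$. This function is nonnegative, and its zeros are double zeros at the nodes. The quotients $\widehat{\mathsf a}_n/\varsigma$ and $\widehat{\mathsf b}_n/\varsigma$ are continuous in $\rho\ge0$, and locally uniformly of polynomial growth in $n$. By the second expression in \eqref{Hdef}, $G_\rho(\tau)=H_\rho(\tau)/\varsigma(\rho)$ is jointly continuous, and holomorphic in $\tau$. Moreover $G_\rho(it)/H_0(it)$ extends continuously to $\rho\ge0$, $t\ge0$.

No $G_\rho$ vanishes identically. At a node this follows from
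\[
2G_\rho(\tau)-G_\rho(\tau+1)-G_\rho(\tau-1)=2\,\frac{1-\cos\pi\rho}{\varsigma(\rho)}\,e^{\pi i\rho\tau},
\]
where the quotient has a nonzero limit.

We know that $G_0(it)>0$. Let $\rho_*\ge0$ be the supremum of the numbers $\rho'$ such that $G_\rho(it)\ge0$ for all $t>0$ and all $\rho\le\rho'$. Suppose that $\rho_*<\infty$. By Lemmas \ref{LM1} and \ref{LM2} and a passage to the limit, $G_{\rho_*}(it)/P(t)$ is nondecreasing and $G_{\rho_*}(it)/H_0(it)$ is nonincreasing. Both are nonnegative and not identically zero. So the first has a positive, possibly infinite, limit as $t\to\infty$, and the second is positive on $[0,\infty)$.

By continuity, for any fixed $t_0$ we have $G_\rho(it)>0$ for $0<t\le t_0$ and $\rho$ near $\rho_*$. We claim that, for a suitable $t_0$, the same holds for $t\ge t_0$. By \eqref{Lser}, $\LL(it,\cdot)/P(t)$ converges in the Schwartz space as $t\to\infty$. There are three cases.
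\begin{itemize}
\item If $\rho_*<2n_0$, then $e^{\pi\rho t}H_\rho(it)\to1$ uniformly near $\rho_*$.
\item If $\rho_*>2n_0$, then $H_\rho(it)/P(t)$ converges in $C^2$ as a function of $\rho$ near $\rho_*$. So $G_\rho(it)/P(t)$ converges uniformly there to a continuous function, which is positive at $\rho_*$.
\item If $\rho_*=2n_0$, put $b=\rho-2n_0$. Taylor's formula at the double zero gives, for large $t$ and small $b$, with some $c>0$,
\[
\frac{H_\rho(it)}{b^2P(t)}=\frac{\pi^2t^2e^{-2\pi n_0t}}{P(t)}\int_0^1(1-s)e^{-\pi tbs}\,\d s+O(1)\ge c\min\{t,1/|b|\}-O(1).
\]
\end{itemize}
The claim follows in each case, and it contradicts the definition of $\rho_*$. Hence $H_\rho(it)\ge0$ for all $\rho\ge0$ and $t>0$. Theorem \ref{Thm1} now follows from \eqref{quot2} and Lemmas \ref{LM1} and \ref{LM2}. \qed

\section{Proofs of Theorems \ref{Thm2} and \ref{Thm3}}

\subsection{Proof of Theorem \ref{Thm2}}

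\subsubsection{Proof of part {\rm(i)}}
Let $\Sigma(\x)=\sum_ja_je^{2\pi i\x\cdot\y_j}$. Write $\F_\lambda=(\F_\lambda-\LL_\lambda)+\LL_\lambda$, apply Fourier inversion to the last term, and use \eqref{origin} for the diagonal. This gives
\begin{equation}\label{Dform}
\{D(\lambda)+1\}\sum_ja_j^2=\sum_{j\ne l}a_ja_l\,\frac{(\F_\lambda-\LL_\lambda)(\y_j-\y_l)}{P(\lambda)}+\int_{\R^N}\frac{\widehat\LL_\lambda(\x)}{P(\lambda)}\,|\Sigma(\x)|^2\,\d\x .
\end{equation}
By Theorem \ref{Thm1}, every term on the right is nondecreasing.

\subsubsection{Proof of part {\rm(ii)}}
Let $W_1$ and $W_2$ be the increments of the two functions in \eqref{quot} from $\lambda_1$ to $\lambda_2$. They are nonnegative Schwartz functions of $\x$, with zero sets $Z$ and $Z\cup\{0\}$ respectively. Let $Y$ run through the sequence, and let $M=\#Y$. By \eqref{Dform}, Plancherel's identity and the boundedness of $W_2$,
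\begin{equation}\label{small}
\sum_{\y\ne\y'\in Y}W_1(\y-\y')=o(M),\qquad\|\widehat W_2*\delta_Y\|_2^2=o(M).
\end{equation}
Since $W_1(0)>0$, the sum of the squared numbers of points of $Y$ in the cubes of a fine fixed grid is $O(M)$. Consequently $\sum_{\y,\y'\in Y}(1+|\y-\y'|)^{-N-1}=O(M)$.

Suppose that, for some $\mathcal W$ and along a subsequence, a positive proportion of the $\y\in Y$ have $\delta_{Y-\y}\notin\mathcal W$. For a large constant $C$, a positive proportion also satisfy $\sum_{\y'}(1+|\y-\y'|)^{-N-1}\le C$. A ball of radius $r$ contains $O_{C,r}(1)$ points of the latter kind. By averaging \eqref{small} and a diagonal argument, we can choose one such point $\y$ in each $Y$ so that, for every $r$, the contributions to \eqref{small} from the ball of radius $r$ about $\y$ tend to zero.

Along a further subsequence, $\delta_{Y-\y}$ converges vaguely and as a tempered distribution. The limit is $\delta_X$ for a set $X\ni0$ whose nonzero differences lie in $Z$, and $\widehat W_2*\delta_X=0$. Thus the support $\mathcal Z$ of $\widehat{\delta_X}$ lies in $Z\cup\{0\}$. It contains $0$, because $\delta_X$ is a nonzero positive measure.

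As in \cite[Lemma 8.2]{CE}, the inner products of points of $X$ are integers, so $X$ generates an even lattice $L$. The distribution $\widehat{\delta_X}$ is periodic under $L^*=\{{\bf w};\ {\bf w}\cdot L\subset\Z\}$. Hence $L^*\subset\mathcal Z\subset Z\cup\{0\}$. This forces $L$ to have full rank and $L^*$ to be even. Therefore $L=L^*$, and $L$ is isometric to $\Lambda$.

If ${\bf z}\in\mathcal Z$ and ${\bf w}\in L$, then $|{\bf z}+{\bf w}|^2$, $|{\bf z}|^2$ and $|{\bf w}|^2$ are even, so ${\bf z}\in L^*$. Thus $\widehat{\delta_X}$, viewed on the torus $\R^N/L^*$, is supported at the origin. Its Fourier coefficients are given by the indicator function of $X$ on $L$, which must then be a polynomial, and hence constant. So $X=L$, contradicting $\delta_{Y-\y}\notin\mathcal W$. \qed

\subsection{Proof of Theorem \ref{Thm3}}
The class of kernels is invariant under dilations, so we may take $\delta^2=2n_0$. We write $\Q_\mu=\int\F_\lambda\,\d\nu(\lambda)$ with $\nu\ge0$. Since $\Q_\mu\ge0$, we may replace $a_j$ by $|a_j|$.

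By the spacing condition, the expression in braces in the definition of $D$ is $O(e^{-2\pi n_0\lambda})$ as $\lambda\to\infty$. Since $P(\lambda)\sim c\lambda e^{-2\pi n_0\lambda}$, we get $D(\lambda)\to0$. Theorem \ref{Thm2} (i) now gives $D\le0$ on $(0,\infty)$, that is,
\[
\sum_{j\ne l}a_ja_l\,\F_\lambda(\y_j-\y_l)\le\{\Theta(\lambda)-1\}\sum_ja_j^2\qquad\text{for all }\lambda>0 .
\]
Integration against $\nu$ proves \eqref{hilb}. The points of $\Lambda$ in large balls, with $a_j=1$, show that $C$ cannot be lowered.

Along a sequence as in the last assertion we have $\int DP\,\d\nu\to0$. Choose $\lambda_1$ with $\nu((0,\lambda_1])>0$. Since $D$ is nonpositive and nondecreasing, $D(\lambda_1)\to0$ and $D(2\lambda_1)\to0$. So Theorem \ref{Thm2} (ii) applies. \qed

\section{Applications}\label{App}

\subsection{Some examples}

\subsubsection{Power functions}
For $s>N$, the kernel $|\y|^{-s}$ is a multiple of $\Q_\mu$ with $\d\mu=\lambda^{(N-s)/2-1}\d\lambda$. The Fourier expansions of the theta series \cite{CS} give \eqref{power8} for $N=8$. For $N=24$ they give the sharp inequality
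\[
\sum_{j\ne l}\frac{a_j\overline{a_l}}{|\y_j-\y_l|^s}\le\frac{65520}{691}\,\frac{2^{s/2}}{\delta^s}\Big\{\zeta(s/2)\,\zeta(s/2-11)-L(s/2,\Delta)\Big\}\sum_j|a_j|^2,
\]
where $L(s,\Delta)$ is the Dirichlet series of Ramanujan's tau function.

\subsubsection{The two ends of the formula}
Let $X$ be a periodic set with $\varrho$ points per unit volume. Let $\Theta_X(\lambda)$ be the average over $\y\in X$ of $\sum_{\y'\in X}\F_\lambda(\y-\y')$. Exhausting $X$ by finite pieces, we see that $(\Theta_X-\Theta)/P$ is nondecreasing. It tends to $\varrho-1$ as $\lambda\to0$.

If $\varrho=1$, we get $\Theta_X\ge\Theta$, which is the universal optimality of \cite{CKMRV} for periodic sets. If $X$ has minimal distance at least $\sqrt{2n_0}$, the limit as $\lambda\to\infty$ is $0$. So $\varrho\le1$, which is the packing theorem of \cite{Via,CKMRV24}.

\subsection{Crystallization on the Leech lattice}
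The crystallization conjecture \cite{BL} predicts that particles with an attractive-repulsive interaction arrange themselves periodically when no density is prescribed. Theil \cite{Th} proved this in the plane for potentials with a narrow well. For Lennard-Jones potentials, the problem restricted to lattices is studied in \cite{BP,LW}. B\'etermin and Petrache \cite{BP} conjectured that in dimension $24$ the Leech lattice is optimal among lattices for all exponents. These potentials are not positive mixtures of Gaussians, so universal optimality does not apply.

We state the result for $N=24$, although the deduction uses only Theorem \ref{Thm2}. Let $\mu\ne0$ be a real Radon measure on $(0,\infty)$ which is nonpositive on $(0,\lambda_0)$ and nonnegative on $(\lambda_0,\infty)$, for some $\lambda_0>0$. Assume that $\int(1+\lambda^{-N/2})e^{-\varepsilon\lambda}\,\d|\mu|(\lambda)<\infty$ for all $\varepsilon>0$. Put
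\[
V(\x)=\int_0^\infty\F_\lambda(\x)\,\d\mu(\lambda),\qquad e(a)=\sum_{\x\in\Lambda\setminus\{0\}}V(a\x),\qquad\mathcal E(Y)=\frac1{\#Y}\sum_{\y\ne\y'\in Y}V(\y-\y').
\]

\begin{theorem}\label{Thm4}
Let $N=24$, and suppose that $e'(a)=0$ for some $a>0$. Then $\mathcal E(Y)\ge e(a)$ for every nonempty finite set $Y\subset\R^{24}$, and $\inf_{\#Y=M}\mathcal E(Y)\to e(a)$ as $M\to\infty$. Every sequence of finite sets with $\mathcal E(Y)\to e(a)$ crystallizes on $a\Lambda$.
\end{theorem}

\begin{proof}
After a dilation we may assume that $a=1$. Then $0=e'(1)=-N\int P\,\d\mu$. With all $a_j=1$, Theorem \ref{Thm2} (i) gives
\[
\mathcal E(Y)-e(1)=\int_0^\infty\{D(\lambda)-D(\lambda_0)\}P(\lambda)\,\d\mu(\lambda)=\int_0^\infty|D(\lambda)-D(\lambda_0)|\,P(\lambda)\,\d|\mu|(\lambda)\ge0 .
\]
The $M$ points of $\Lambda$ nearest to the origin have $\mathcal E\to e(1)$. The measure $\mu$ is not concentrated at $\lambda_0$, since $\int P\,\d\mu=0$. So there is a fixed $\lambda_1\ne\lambda_0$ such that $\mathcal E(Y)\to e(1)$ implies $D(\lambda_1)-D(\lambda_0)\to0$. Now apply Theorem \ref{Thm2} (ii).
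\end{proof}

For $V(\x)=|\x|^{-s_1}-|\x|^{-s_2}$ with $s_1>s_2>24$, the measure $\mu$ has density
\[
\frac{\pi^{s_1/2}}{\Gamma(s_1/2)}\lambda^{s_1/2-1}-\frac{\pi^{s_2/2}}{\Gamma(s_2/2)}\lambda^{s_2/2-1},
\]
which changes sign once. The hypothesis $e'(a)=0$ holds for
\[
a^{s_1-s_2}=\frac{s_1\zeta_\Lambda(s_1)}{s_2\zeta_\Lambda(s_2)},\qquad\zeta_\Lambda(s)=\sum_{\x\in\Lambda\setminus\{0\}}|\x|^{-s}.
\]
So Theorem \ref{Thm4} covers every Lennard-Jones potential with a summable tail. Applied to large pieces of a lattice, it proves the conjecture of \cite{BP} in dimension $24$, uniqueness included.

\smallskip
\noindent{\sc Remark:} Our method does not give the best constant in the lower Hilbert-type inequality of \cite[\S6.2]{CL}. It also does not reach $N=2$. Universal optimality of the triangular lattice has recently been announced in \cite{OAI}, and it is natural to ask whether Theorem \ref{Thm2} holds there too.

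\end{document}
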